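\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{defi}[thm]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\one}{\mathbf 1}

\title{Brownian motion for a ball of arbitrary mass in a collisionless gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A ball moves in $\RR^d$, $d\ge3$, and collides elastically with an infinite ideal gas in thermal equilibrium (the Rayleigh gas). We prove that its diffusively rescaled trajectory converges to a non-degenerate Brownian motion, for every fixed mass and every fixed density. No parameter is small and all recollisions are kept. The proof couples different states of the system by means of fast particles, and uses compensated integrability to show that energy cannot remain trapped near the ball.
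\end{abstract}
\maketitle

\section{Introduction}

We study a ball of radius $1$ and mass $M$ immersed in an infinite gas of point particles of mass $1$ in $\RR^d$. The particles do not interact with each other, and all bodies move freely between collisions. Let $X_t$ and $V_t$ be the position and velocity of the ball. A particle of velocity $v$ which reaches the point $X_t+n$, $|n|=1$, is reflected elastically:
\begin{equation}\label{coll}
v'=v+pn,\qquad V'=V-\frac pM n,\qquad p=\frac{2M}{M+1}\,r,\qquad r=(V-v)\cdot n>0 .
\end{equation}
Only the initial state is random. We write $\varphi$ and $\varphi_1$ for the standard Gaussian densities on $\RR^d$ and $\RR$.

\begin{hypo}\label{hyp}
We have $d\ge3$, $M>0$, $\rho>0$ and $X_0=0$. The vector $\sqrt M\,V_0$ has density $\varphi$. The particles form an independent Poisson process on $\{|x|>1\}\times\RR^d$ with intensity $\lambda(dx,dv)=\rho\,\varphi(v)\,dx\,dv$.
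\end{hypo}

Other radii and temperatures reduce to this case by a change of units.

\subsection{Main result}

\begin{thm}\label{main}
Under Hypothesis \ref{hyp}, there is $\sigma\in(0,\infty)$ such that $(T^{-1/2}X_{Tt})_{t\ge0}$ converges in law in $C([0,\infty),\RR^d)$, as $T\to\infty$, to $\sigma$ times a standard Brownian motion. Moreover $\EE|X_T|^2=d\sigma^2T+O(T^{1-\kappa})$ for some $\kappa>0$.
\end{thm}

Since $(V_t)$ is stationary, the Green--Kubo formula follows.

\begin{coroll}
Under Hypothesis \ref{hyp}, $\sigma^2=\frac2d\lim_{T\to\infty}\int_0^T(1-t/T)\,\EE[V_0\cdot V_t]\,dt$.
\end{coroll}

\subsection{Bibliography and discussion}

Deriving Brownian motion in this model is a classical problem, surveyed by Sz\'asz and T\'oth \cite{STs}. For $d=1$ and $M=1$ collisions merely exchange labels, and it was solved by Harris \cite{Ha} and Spitzer \cite{Sp}. For $d=1$ and other masses, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST1} bounded the limiting variance. Ergodic and limit theorems are also known when barriers confine the tagged particle, see Erd\H os and Tuyen \cite{ET} and the references there.

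Most other results let a parameter degenerate, so that recollisions become negligible. As $M\to\infty$, Holley \cite{Ho} and D\"urr, Goldstein and Lebowitz \cite{DGL} obtain an Ornstein--Uhlenbeck process. Sz\'asz and T\'oth \cite{ST2} obtain a Wiener process in $d=1$ when $M$ grows with the time scale. Diffusion is derived in low density limits by Matthies and Syntaka \cite{MS} for a Rayleigh gas, by Bodineau, Gallagher and Saint-Raymond \cite{BGS} for hard spheres, and by Lutsko and T\'oth \cite{LT} for the Lorentz gas. Bodineau and Le Bris \cite{BL} recently treated a mean field limit. For a quantum particle of large mass weakly coupled to phonons, De Roeck and Kupiainen \cite{DK} prove diffusion at fixed parameters.

We know of no published central limit theorem for the unconfined Rayleigh gas at fixed parameters when $d\ge2$. Theorem \ref{main} covers all parameters when $d\ge3$, including equal masses and a light ball. It says nothing about $d\le2$.

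\subsection{Strategy for the proof and plan of the paper}

Our starting point is the coupling of Bernou and Fournier \cite{BF} for a collisionless gas in a vessel. There, two trajectories are merged in a high-speed regime, and slow velocities dictate a polynomial rate. We have no random wall, so the randomness has to come from fast particles, which arrive from far away and leave for good. In Section \ref{S4} we use them to merge two states of the ball. In Section \ref{S6} we deduce a coupling which shows that past and future displacements are almost independent, with a polynomial error due to slow particles.

This gives the theorem (Section \ref{S7}) once we know that $|X_T|\le T^{1/2+\epsilon}$ with very high probability (Section \ref{S5}). For that bound we must control states of probability $e^{-N}$ by events of probability $e^{-\epsilon N}$. Such a state may have so much energy near the ball that the fast particles are caught again. Section \ref{S3} shows that this cannot last. It may also have particles almost touching the ball or each other, and we disperse them in Section \ref{S5}.

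Several tools come from elsewhere. That fast particles do not recollide is already used in \cite{Ho,DGL}. Section \ref{S3} rests on Serre's inequality and on his tensor for hard spheres \cite{Se1,Se2}, and on virial estimates as in \cite{Il}. Section \ref{S4} is a canonical path argument \cite{DS}, written with Haj\l asz gradients \cite{Hj}. Section \ref{S5} is modelled on the $H_{-1}$ and forward--backward methods of \cite{KV,LZ}.

\section{Probabilistic setting}

The constants $C,c>0$ may depend on $d,M,\rho$, while $K$ depends only on $d$. All may change from line to line.

A state is a pair $\omega=(V,\eta)$, where $\eta$ is the set of particles $z=(x,v)$, with positions measured from the centre of the ball. Its law is $\PP$. The \emph{gap} of $z$ is $|x|-1$. We write $\omega+z$ for the state with $z$ added, $J$ for the reversal of all velocities, and $\Phi_t\omega$ for the state at time $t$.

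Let $\xi$ be a Poisson process of intensity $\lambda$ on all of $\RR^{2d}$. Its law is invariant under $\theta_{t,y}(x,v)=(x+tv-y,v)$, and we put $\theta_y=\theta_{0,y}$. For $U\subset\RR^d$, $\xi\setminus U$ is obtained by removing the particles located in $U$. Thus $\eta$ has the law of $\xi\setminus B$, where $B$ is the closed unit ball. We often use Mecke's formula $\EE\sum_{z\in\eta}h(z,\omega)=\EE\int h(z,\omega+z)\lambda(dz)$.

\subsection{The dynamics}

The following facts are classical.

\begin{lemma}\label{dyn}
Almost every state is \emph{regular}: the motion exists for all $t\in\RR$, with locally finitely many collisions, all binary and non-tangential. The maps $\Phi_t$ and $J$ preserve $\PP$, and
\begin{equation}\label{speed}
\PP\Big(\sup_{[0,T]}|V_t|>b\Big)\le C(1+T)e^{-Mb^2/3}.
\end{equation}
\end{lemma}

\begin{proof}
On a large torus the system is a finite-dimensional billiard, so existence and invariance hold \cite[Chapter 6]{CFS}. Given $V_0$, a collision occurs before time $h$ with probability at most $C(1+|V_0|)h$. On the event in \eqref{speed}, either $|V_T|>b$, or for all large $m$ one of the $m$ equal subintervals of $[0,T]$ starts with $|V|>b$ and contains a collision. Stationarity and Fatou's lemma give \eqref{speed}, uniformly in the torus.

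Fix $T$ and $b$. Finitely many free trajectories meet $B(0,1+bT)$ during $[-T,T]$, and their energy and that of the ball bound all speeds after collisions. Hence, outside an event whose probability vanishes as the torus grows, a toric motion with $|V_t|\le b$ coincides in any given bounded region with a motion in $\RR^d$. We conclude by letting $b\to\infty$.
\end{proof}

For any $z=(x,v)$ with $|x|>1$, set $\zeta(z)=\inf\{t>0:|x+tv-X_t|\le1\}$. If $z\in\eta$, this is the time of its \emph{first collision}.

\begin{lemma}\label{first}
In the filtration generated by $V_0$ and the first collisions, the process $\{(\zeta(z),z):z\in\eta\}$ has for compensator the image of $\lambda$ by $z\mapsto(\zeta(z),z)$. In the variables $(t,n,v)$, this compensator is at most $\rho\,((V_t-v)\cdot n)_+\varphi(v)\,dt\,dn\,dv$.
\end{lemma}

\begin{proof}
Adding $z$ changes neither $\zeta(z)$ nor the history before $\zeta(z)$. So Mecke's formula, applied to a predictable function, gives the first claim. The second follows from the change of variables $x=X_t+n-tv$.
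\end{proof}

In particular, if $\mathcal N$ counts the first collisions in a predictable set and $\Lambda$ is its compensator, then
\begin{equation}\label{expm}
\EE\exp\big(u\mathcal N-(e^u-1)\Lambda\big)\le1,\qquad u\in\RR .
\end{equation}

\subsection{Two deterministic facts}

Consider the ball and $m$ particles, with masses $m_i$, positions $x_i$ and velocities $v_i$, $0\le i\le m$.

\begin{lemma}\label{det}
(i) The total number of collisions is bounded in terms of $m$, $M$ and $d$.

(ii) If $\psi$ is smooth and convex, then $\sum_im_i\nabla\psi(x_i)\cdot v_i$ and $\sum_{i,j}m_im_j\nabla\psi(x_i-x_j)\cdot(v_i-v_j)$ have only non-negative jumps.
\end{lemma}

\begin{proof}
Consider a Euclidean billiard outside $m$ convex sets $B_i$ with non-empty intersection, such that $\operatorname{dist}(\cdot,\bigcap_IB_i)\le C\max_I\operatorname{dist}(\cdot,B_i)$ for every set of indices $I$. By \cite{BFK}, its number of collisions is bounded in terms of $m$ and $C$. Here $B_i=\{|x_i-x_0|\le1\}$ in the kinetic metric, and the condition holds since each particle can be moved to the ball separately. Point (ii) follows from \eqref{coll} and the monotonicity of $\nabla\psi$.
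\end{proof}

\section{The energy does not stay near the ball}\label{S3}

We measure the energy near the ball by
$$H_R(V,\eta)=\min_{u\in\RR^d}\Big(|u|^2+M|V-u|^2+\sum_{(x,v)\in\eta,\ |x|\le R}|v-u|^2\Big).$$
If $H_R\le a^2$, the ball and the particles within distance $R$ have speed at most $Ca$.

\begin{prop}\label{hot}
There is $\alpha\in(0,\frac1{100d})$ such that, for large integers $N$, with probability at least $1-Ce^{-N}$:

(i) $|X_t|\le N^{1.05}$ for all $t\in[0,N^{0.65}]$;

(ii) $H_{N^{6\alpha}}(\Phi_t\omega)\le N^{1-2\alpha}$ for some $t\in[0,N]$.
\end{prop}

We use the following inequality, in which the divergence is taken row by row.

\begin{thm}[Serre \cite{Se1}]\label{serre}
If $A$ is a smooth, compactly supported field of symmetric non-negative matrices of size $1+d$ on $\RR^{1+d}$, then $\int(\det A)^{1/d}\le K\|\operatorname{Div}A\|_{L^1}^{1+1/d}$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{hot}]
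We write $x\lesssim y$ if $x\le N^{K\alpha}y$ for large $N$, and choose $\alpha$ at the end. Let $a^2=N^{1-2\alpha}$, and let $R$ be the least power of $2$ above $N^{6\alpha}$. Let $\ell$ be the minimum of $N$ and the time of the $N$-th first collision. By \eqref{speed} and \eqref{expm}, we may assume that $|V_t|\le C\sqrt N$ on $[0,N]$ and that $\lambda(\zeta\le\ell)\le CN$.

\medskip\noindent\textbf{Step 1.} We cover the curve $\{(t,X_t):t\le\ell\}$ by disjoint dyadic cubes $Q\subset\RR^{1+d}$ of sides $s_Q\ge R$, with
\begin{equation}\label{cover}
\sum_Qs_Q^d\lesssim N,\qquad \#\{Q\}\le CR^{-1}N\log N .
\end{equation}
Let $h$ be the minimum of $\sum s^d$ over covers by dyadic cubes of sides $s\ge1$. By Frostman's argument (max-flow min-cut on the dyadic tree), the curve carries a measure $\mu$ of mass $h$ giving mass at most $s^d$ to each such cube. For $|v|\le1$, let $g(x,v)$ be the $\mu$-measure of $\{(t,X_t):|x+tv-X_t|\le1\}$. Then $\int g\,dx\,dv=ch$.

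Two points $q,q'$ of the curve are both counted for a set of $(x,v)$ of volume at most $C(1+|q-q'|)^{-d}$. Hence $\int g^2\le Ch\log N$, and $\{g>0\}$ has volume at least $ch/\log N$. On this set $\zeta\le\ell$ or $|x|\le1$. Therefore $h\le CN\log N$.

In an optimal cover, replace the cubes of side less than $R$ by their ancestors of side $R$. The first bound in \eqref{cover} follows. Unless the curve has diameter $O(R)$, connectedness shows that the original cubes within distance $R$ of a new cube satisfy $\sum\min(s,R)\ge cR$. An original cube is counted in this way at most $C(1+(s/R)^d)$ times. This gives the second bound.

\medskip\noindent\textbf{Step 2.} Let $Q^*$ be the cube concentric with $Q$ of side $5s_Q$. Consider the finite system made of the ball and of the particles whose free trajectory meets some $Q^*$. There are $e^{o(N)}$ possible covers. For each of them, the free trajectories meeting $\bigcup Q^*$ satisfy $\int e^{(1+|v|^2)/4}d\lambda\le C\sum s_Q^d$. By the exponential formula for Poisson processes and a union bound, we may thus assume that
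\begin{equation}\label{total}
\sum_im_i(1+|v_i|^2)\lesssim N .
\end{equation}

Extend the motion of this system from $[0,\ell]$ to $[-CN,CN]$ by free flight. Define a matrix-valued measure $A$ as the sum of the terms $m_i(1,v_i)^{\otimes2}dt$ along the trajectories and, for each collision, of $p\,(0,n)^{\otimes2}$ times length on the segment from $(t,X_t)$ to $(t,X_t+n)$. By \eqref{coll}, $\operatorname{Div}A$ is carried by the ends of the trajectories, so its mass is $\lesssim N$.

For each dyadic $s$, mollify $A$ at scale $s$, so that the result is at least $cs^{-d-1}A(Q^*)$ on every $Q$ of side $s$. Applying Theorem \ref{serre} and summing over $s$, we get
\begin{equation}\label{ci}
\sum_Q\big(s_Q^{-d-1}\,m_Q\det S_Q\big)^{1/d}\lesssim N^{1+1/d}.
\end{equation}
Here $m_Q$ is the time-time entry of $A(Q^*)$ and $S_Q$ is its Schur complement. That is, $S_Q$ is the sum of the collision terms and of $\int\sum_im_i(v_i-\bar v_Q)^{\otimes2}dt$ over $Q^*$, where $\bar v_Q$ is the mean velocity in $Q^*$.

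\medskip\noindent\textbf{Step 3.} In this step we assume that $\ell<N$, so that there are $N$ first collisions. By \eqref{total}, all but $N/8$ of them involve a particle of initial speed $\lesssim1$, and we keep only those. Let $k_Q$ be their number while $(t,X_t)\in Q$, and let $t_Q$ be the time spent by the curve in $Q$. Let $\lambda_1\le\lambda_2$ be the two smallest eigenvalues of $\sum r\,n\otimes n$ over these $k_Q$ collisions, with orthonormal eigenvectors $e_1,e_2$. We show that, outside an event of probability $e^{-N}$, the cubes with
\begin{equation}\label{degen}
\sqrt{\lambda_1\lambda_2}\le N^{-\alpha}k_Q^2/t_Q
\end{equation}
contain fewer than $N/4$ collisions.

In any cube, half of the collisions lie in
$$U=\{(r,n):r\le N,\ \sqrt r\,|n\cdot e_i|\le\beta_i\text{ for }i=1,2\},\qquad\beta_i=2\sqrt{\lambda_i/k_Q}.$$
This remains true if we replace $\beta_i$ by the least power of $2$ above $\beta_i+N^{-5}$, and $(e_1,e_2)$ by a point of a fixed net of mesh $N^{-6}$. By Lemma \ref{first}, first collisions in $U$ occur at rate at most
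$$C\int\sup\{r:(r,n)\in U\}\,dn\le C\int_0^N\min\Big(1,\frac{\beta_1\beta_2}r\Big)dr\le C\beta_1\beta_2\log N .$$
Under \eqref{degen}, the corresponding compensator in $Q$ is thus at most $N^{-\alpha/2}k_Q$. By \eqref{cover}, there are $e^{o(N)}$ choices of a family of cubes and of their sets $U$. For each choice, \eqref{expm} bounds by $e^{-c\alpha N\log N}$ the probability of $N/8$ collisions with a compensator below $N^{1-\alpha/2}$. This proves the claim.

We also discard the cubes with $k_Q<Ns_Q^d/(8\sum s^d)$. The remaining cubes contain at least $N/2$ collisions. They satisfy $m_Q\gtrsim k_Qs_Q\gtrsim s_Q^{d+1}$, since each of their particles spends a time $\gtrsim s_Q$ in $Q^*$ before colliding. As eigenvalues are monotone in the matrix, they also satisfy $\det S_Q\gtrsim(k_Q^2/t_Q)^{d-1}\operatorname{tr}S_Q$ and $\operatorname{tr}S_Q\gtrsim k_Q^2/t_Q$.

\medskip\noindent\textbf{Step 4.} If $\ell<N$, then \eqref{ci} and the Cauchy--Schwarz inequality give
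$$N^2/\ell\lesssim\sum k_Q^2/t_Q\lesssim N^{1+1/d}.$$
So $\ell\gtrsim N^{2/3}$ in all cases. Since $\sup_{t\le\ell}|X_t|\le C\sum s_Q\lesssim N$, (i) holds for small $\alpha$.

Assume from now on that (ii) fails. If $\ell<N$, the cubes kept in Step 3 satisfy $\operatorname{tr}S_Q\gtrsim Nt_Q$. Indeed, if $|\bar v_Q|^2\le a^2/2$, this follows from $H_R>a^2$. Otherwise it follows from the slow incoming particles, because $k_Qs_Q\ge t_Q$. Now \eqref{ci} reads $\sum k_Q(k_Q/t_Q)^{1-2/d}\lesssim N$. By Jensen's inequality, $\ell\gtrsim N$. This is also true if $\ell=N$.

\medskip\noindent\textbf{Step 5.} The diameters of the paths of the ball over the unit intervals $[j,j+1]\subset[0,\ell]$ add up to at most $C\sum s_Q^2\lesssim N$. So half of them are at most some $R'$, with $R\le R'\lesssim1$. Fix such an interval, and let $m$ be the number of particles which come within distance $R$ of the ball during it.

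Apply the first part of Lemma \ref{det}(ii) to these particles and the ball, with $\psi(x)=(R'^2+|x-X_j|^2)^{1/2}$. Between collisions the derivative is at least $ca^2/R'$. The functional is bounded by $\sum m_i|v_i|\lesssim\sqrt{(m+1)N}$. Hence $m\gtrsim N$.

By \eqref{total}, half of these particles stay within a distance $R''\lesssim1$ of the ball throughout the interval, and at each time half of those have $|v|^2\le a^2/2$. Using their velocities as $u$ in the definition of $H_R$, we find that $\sum m_im_{i'}|v_i-v_{i'}|^2\gtrsim N^2$, the sum being over the bodies within distance $R''$ of the ball.

Finally, apply the second part of Lemma \ref{det}(ii) to the whole system, with $\psi(x)=(R''^2+|x|^2)^{1/2}$. The functional is $\lesssim N^2$ in absolute value, and it increases by $\gtrsim\ell N^2$ on $[0,\ell]$. For small $\alpha$, this contradicts $\ell\gtrsim N$.
\end{proof}

\section{Elementary couplings}\label{S4}

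In this section we show that a function which is almost invariant under the flow, and which ignores remote fast particles, is also almost invariant under several other changes of the state.

\subsection{Notations and preliminary results}

For large $N$, set
$$a_0=N^{1/2-\alpha},\qquad R=N^{3\alpha},\qquad L=N^{5\alpha},\qquad R_1=N^{6\alpha}.$$
A regular state is \emph{good}, written $\omega\in\CG$, if the following hold:
\begin{itemize}
\item for $|s|,|t|\le N^3$, we have $|V_t|\le C_0\sqrt N$ and
\begin{equation}\label{flight}
|X_t-X_s|\le N^{0.4}|t-s|+N^{1.1};
\end{equation}
\item the particles with $|x|\le N^5(1+|v|)$ have speed at most $C_0\sqrt N$;
\item $\sum_{|x|\le R_1}(1+|v|^2)\le C_0N$.
\end{itemize}
By Proposition \ref{hot}(i) and stationarity, \eqref{flight} fails somewhere in an interval of length $T\ge1$ with probability at most $CTe^{-N}$. Thus $\PP(\CG^c)\le CN^3e^{-N}$ if $C_0$ is large. For $\omega\in\CG$ and $4\le R'\le R_1$, conservation of energy in the frame $u$ gives
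\begin{equation}\label{persist}
H_{R'/2}(\Phi_t\omega)\le H_{R'}(\Phi_s\omega)\qquad\text{for }|s|,|t|\le cR'/\sqrt N .
\end{equation}

A particle is \emph{fast} if $|v|>2N^{0.4}$. Let $\CK^\pm$ be the set of fast particles with $\pm x\cdot v>N^2|v|$. As long as \eqref{flight} holds, those of $\CK^+$ do not meet the ball in the future, nor those of $\CK^-$ in the past. A \emph{test function} is a measurable $f$, with $|f|\le1$, depending only on $V$ and on the particles outside $\CK^+\cup\CK^-$. We set
$$\CE(f)=e^{-N/2}+\sup_{|t|\le3N^2}\EE|f\circ\Phi_t-f| .$$

\begin{defi}
A relation between states has \emph{cost} $\Gamma$ if, for each test function $f$, there is $e\ge0$ with $\EE e\le\Gamma\CE(f)$ and $|f(\omega)-f(\omega')|\le e(\omega)+e(\omega')$ for all related $\omega,\omega'$. A positive kernel $\Pi$ has \emph{weight} $\Gamma$ if $\PP\Pi\le\Gamma\PP$.
\end{defi}

Adding $2\cdot\one_{\CG^c}$ to $e$, we may declare that a state outside $\CG$ is related to every state.

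We shall compose relations as follows. Suppose that each pair $(\omega,\omega')$ of a new relation is joined by a random chain of at most $\Gamma_1$ steps of a relation of cost $\Gamma$. Suppose that each intermediate state has law at most $\Pi(\omega,\cdot)+\Pi(\omega',\cdot)$, for a fixed kernel $\Pi$ of weight $\Gamma_2\ge1$. Then the new relation has cost $3\Gamma\Gamma_1\Gamma_2$: take $e+2\Gamma_1\Pi e$.

Invariance and Mecke's formula give the following weights, where densities may depend on the state.
\begin{itemize}
\item Applying $\Phi_t$, or applying $\theta_{t,y}$ when no particle ends in $B$, has weight $1$ for fixed parameters. It has weight $\Gamma N^K$ if the parameters are $O(N)$ and have density at most $\Gamma$.
\item Redrawing $V$ in $B(0,a)$, or adding to a good state a particle in $B(0,2)\times B(0,a)$, with density at most $\Gamma$, has weight $C\Gamma Ne^{Ca^2}$.
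\item Removing one particle from $B(0,2)$ has weight $C$. Emptying a fixed region $U$ has weight $e^{\rho|U|}$.
\end{itemize}

A fast particle with $|x|\le N$ is \emph{free in the future} of $\omega$ if its free trajectory avoids the ball of $\omega$ during $[0,2N^2]$. We define \emph{free in the past} in the same way.

\begin{lemma}\label{basic}
Relate $\omega$ to $\omega'=\Phi_s(\omega+Z)$ if $|s|\le N^2$ and $Z$ is a finite, possibly empty, set of particles which are all free in the future of $\omega$, or all free in its past. This relation has cost $C$.
\end{lemma}

\begin{proof}
In the first case, for $\omega\in\CG$ and $t\in[N^2,2N^2]$, the states $\Phi_t\omega$ and $\Phi_{t-s}\omega'$ differ only in $\CK^+$, by \eqref{flight}. So $f$ takes the same value on them. Average over $t$, and take $e(\omega)=N^{-2}\int_{|t|\le3N^2}|f(\Phi_t\omega)-f(\omega)|dt$. The other case is symmetric.
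\end{proof}

\begin{lemma}\label{free}
Let $\omega\in\CG$ satisfy $H_{R/2}(\omega)\le a^2$, with $a\ge a_0$. Let $|n|=1$ and $Ca\le A\le N^2$, with $C$ large. Outside a set of $w\in n^\perp\cap B(0,N^2)$ of $(d-1)$-volume $o(a^{d-1})$, every particle of positive gap within distance $N^{-3}$ of $(n,An+w)$ is free in the future of $\omega$. The same holds in the past with $-A$.
\end{lemma}

\begin{proof}
By \eqref{persist}, the ball has speed at most $Ca$ up to time $cR/\sqrt N$, so it cannot catch the particle by then. A meeting at a time in $[j,j+1]/\sqrt N$ confines $w$ to a ball of radius $C\sqrt N/j$. Summing over $j\ge cR$ gives the volume $CN^{(d-1)/2}R^{2-d}\le CN^{-\alpha}a_0^{d-1}$.
\end{proof}

\subsection{A coupling result}

\begin{prop}\label{merge}
Let $a_0\le a\le N$ and $\delta\le N^{-5}$. Relate $(V,\eta)$ to $(V',\eta')$ if $|V|,|V'|\le a$ and there is a path $(t_u,y_u)_{u\in[0,1]}$ of length at most $N$, starting at $0$, such that each $\eta_u=\theta_{t_u,y_u}\eta$ has all gaps at least $\delta$ and $H_R(0,\eta_u)\le a^2$, and $\eta_1=\eta'$. This relation has cost $\delta^{-K}e^{Ca^2}$.
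\end{prop}

\begin{proof}
\textbf{Step 1.} We first study a flat model. The ball has position $Y\in\RR^d$. Particle $i$ has a fixed unit vector $n_i$, a scalar position $\gamma_i$ and a scalar velocity $u_i$. It collides when $\gamma_i=Y\cdot n_i$, according to \eqref{coll} with $n=n_i$. We build a motion with eight particles and finitely many transversal binary collisions, such that the ball is at rest at both ends, and all $u_i$ are negative at the start and positive at the end.

Take two particles with $n_i=\pm e_1$, approaching the resting ball with speeds close to $1$. Three bodies on a line form a billiard in a wedge. By unfolding, for generic data there are finitely many binary collisions, after which the velocities along $e_1$ satisfy $v_-<V_1<v_+$. The total momentum is close to $0$, so $v_-<0<v_+$. Call this motion a squeeze. Its image under $(t,x)\mapsto(-t,-x)$ brings the ball from velocity $V_1$ to rest, using two new particles.

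Perform the squeeze, then its image, then both again along $e_2$, separated by long free flights. The distance from a particle to the ball grows linearly along the flights on both sides of its own squeeze. So no other collision occurs.

The map from the initial data $(n_i,\gamma_i,u_i)$ to the final position and velocity of the ball is a submersion at this motion. Indeed, tilt one $n_i$ in a direction $w$ orthogonal to its axis, and adjust $\gamma_i$ to keep the collision times to first order. This gives the ball a non-zero impulse along $w$. A Galilean transformation of the particles of the later squeezes transmits this change to the final time. Two squeezes far apart in time thus vary position and velocity along $w$ independently, and $e_1^\perp+e_2^\perp=\RR^d$.

\medskip\noindent\textbf{Step 2.} Let $\omega,\omega'$ be good and related, with $\eta'=\theta_{t,y}\eta$ and $|y|+a|t|\le c\delta$. Put $\delta_1=c_1\delta$ and $A=C_1a$. Add to $\omega$ a set $Z$ of eight particles
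$$\big((1+\delta_1\gamma_i)n_i,\ A(u_in_i+w_i)\big),\qquad w_i\perp n_i,\ |w_i|\le1 .$$
In units $\delta_1$ for displacements and $A$ for velocities, their dynamics depends smoothly on $\delta_1$, and reduces to the flat model at $\delta_1=0$. For $c_1$ small, no other particle is touched up to the end $t_0$ of the flat motion.

Draw a target position $y''$ uniformly in a ball of radius $c\delta_1$ around the final position of the flat motion, and a target velocity $V''$ uniformly in $B(0,a)$. Set $\omega''=(V'',\theta_{t_0,y''}\eta)$. Select $2d$ flat parameters with invertible Jacobian. Draw the other ones uniformly near their reference values, and the $w_i$ uniformly (in smooth frames of $n_i^\perp$). For $C_1$ large, the inverse function theorem determines the selected parameters so that the ball reaches the target at time $t_0$. Then $Z$ has density at most $\delta^{-K}$, and $\Phi_{t_0}(\omega+Z)=\omega''+Z''$.

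Given the target and the drawn flat parameters, varying the $w_i$ changes the normals by $O(\delta)$ and the initial and final normal velocities by $O(\delta A)$. The latter are of order $A$ and have the signs found in Step 1. Tangential velocities are conserved up to $O(\delta A)$. So, if $\omega''$ is good, Lemma \ref{free} shows that with conditional probability at least $1/2$ given the target, $Z$ is free in the past of $\omega$ and $Z''$ is free in the future of $\omega''$. We condition on this event.

The same construction from $\omega'$, with final time $t_0-t$, gives a set $Z'$ leading to the same $\omega''$. Thus $\omega,\ \omega+Z,\ \omega'',\ \omega'+Z',\ \omega'$ is a chain for Lemma \ref{basic}, with weights $\delta^{-K}e^{Ca^2}$.

\medskip\noindent\textbf{Step 3.} Cut a general path into $\delta^{-K}$ short pieces. Perturb the intermediate points uniformly at scale $\delta^2$, draw the intermediate velocities uniformly in $B(0,1)$, and apply Step 2 with $\delta/2$. That step only needs the energy bound within radius $R-1$.
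\end{proof}

\subsection{Moving the ball through the gas}

Here $a_0\le a\le\sqrt N$ and $\delta\le N^{-5}$.

\begin{lemma}\label{remove}
Relate $(V,\eta+z)$ to $(V,\eta)$ if $|V|\le a$, $H_{2R}(0,\eta+z)\le a^2$, the gap of $z$ is in $[\delta,2\delta]$ and all other gaps are at least $10\delta$. This relation has cost $\delta^{-K}e^{Ca^2}$.
\end{lemma}

\begin{proof}
Let $z=(x,v)$, $\hat x=x/|x|$ and $A=Ca$. Draw $v_*=A'\hat x+w$, with $A'$ uniform in $[A,2A]$ and $w$ uniform in $\hat x^\perp\cap B(0,A)$. Condition on $(x,v_*)$ being free in the future of $(V,\eta)$. By Lemma \ref{free}, this at most doubles the density. By Lemma \ref{basic}, it remains to change $v$ into $v_*$.

Cut the segment $[v,v_*]$ into an even number of steps of length at most $\delta/100$. Add $2\hat x$ to the odd points, and perturb all interior points uniformly by at most $\delta/100$. Two consecutive velocities can then be written $v_-$ and $v_+=v_-+pn$, with $p\in[1,3]$, $|n|=1$ and $|n-\hat x|\le\delta$.

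Draw $W$ with $W\cdot n=v_-\cdot n+\frac{M+1}{2M}p$ and with tangential part uniform in the unit ball. A ball placed at $x-n$ at time $0$, with velocity $W$, turns $(x,v_-)$ into $(x,v_+)$. Let $\omega_\pm$ be the states of this motion at times $\pm t$, with $t$ uniform in $[\delta^2,2\delta^2]$. They are related by the flow.

At time $\pm t$, move the ball straight to the origin, and then return to time $0$. Along this path the $n$-component of the relative position of the particle is at least $1+c\delta^2$, and all other gaps exceed $\delta$. So Proposition \ref{merge} relates $\omega_\pm$ to $(V,\eta+(x,v_\pm))$.

To bound the weights, drop the conditioning and use Mecke's formula. Then $\eta$ is only moved by maps $\theta$ whose parameters are independent of it. The triple $(n+t(W-v_-),v_-,W)$, which describes the particle and the ball in $\omega_-$, has density at most $\delta^{-K}$, since the Jacobian in $(n,t)$ is $(W-v_-)\cdot n\ge1/2$. The same holds for the other states.
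\end{proof}

A segment is \emph{$(a,\delta)$-open} for $\xi$ if each of its points $y'$ satisfies two conditions: $H_{2R}(0,\theta_{y'}\xi)\le a^2$; and at most one particle has $\big||x-y'|-1\big|\le20\delta$, none if $y'$ is an endpoint.

Let $y_0=0,\dots,y_m=y$ be equally spaced, with $m=\lceil2|y|/\delta\rceil$, and let $U_y=\bigcup_jB(y_j,1+2\delta)$. Let $\bar f(\xi)$ be the average of $f(V,\xi\setminus B)$ over $|V|\le1$.

\begin{lemma}\label{move}
For a test function $f$, $|y|\le3L$ and $\Gamma=\delta^{-K}e^{Ca^2}$,
\begin{align}
\EE\big[|f(V,\eta)-f(V,\theta_y(\eta\setminus U_y))|\,;\ |V|\le a,\ [0,y]\text{ open for }\eta\big]&\le\Gamma\CE(f),\label{dig}\\
\EE\big[|\bar f(\xi)-\bar f(\theta_y\xi)|\,;\ [0,y]\text{ open for }\xi\big]&\le\Gamma\CE(f).\label{jump}
\end{align}
\end{lemma}

\begin{proof}
Move the ball from $y_j$ to $y_{j+1}$ by Proposition \ref{merge}. Then remove the particle of gap less than $2\delta$, if there is one, by Lemma \ref{remove}. Each intermediate state results from emptying a fixed region and translating, which has weight $e^{CL}\le e^{Ca^2}$. This proves \eqref{dig}. For \eqref{jump}, apply \eqref{dig} from both ends, and join $\xi\setminus U_y$ to $\theta_y(\xi\setminus U_y)$ by Proposition \ref{merge}.
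\end{proof}

\section{An almost diffusive bound}\label{S5}

We write $V^1$ and $X^1$ for first coordinates. This section proves the next two statements.

\begin{prop}\label{poinc}
For each $\epsilon>0$, all large $N$ and all test functions $f$, we have $|\EE[V^1f]|\le e^{\epsilon N}\CE(f)$.
\end{prop}

\begin{prop}\label{moment}
For all $\epsilon,A>0$ and large $T$, $\PP(|X_T|>T^{1/2+\epsilon})\le T^{-A}$. Hence $\|X_T\|_p\le C_{p,\epsilon}(1+T)^{1/2+\epsilon}$ for all $p<\infty$.
\end{prop}

\subsection{Leaving a crowded state}

\begin{lemma}\label{exit}
Fix a small $\epsilon>0$. There are $a_*=C_\epsilon a_0$, $\delta_*=e^{-K\epsilon N}$ with $K\ge2$, and a random procedure which turns $\omega$ into a state $\omega^*=(V^*,\eta^*)$, with the following properties for large $N$.

(i) It fails with probability at most $e^{K\epsilon N-N}$, and has weight $e^{K\epsilon N}$.

(ii) $\EE[|f(\omega)-f(\omega^*)|\,;\text{ success}]\le e^{K\epsilon N}\CE(f)$ for all test functions.

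(iii) On success, $\omega\in\CG$, $|V^*|\le a_*$, and $[0,y]$ is $(a_*,\delta_*)$-open for $\eta^*$ for three quarters of the points $y\in B(0,L)$.

(iv) It only inspects the particles with $|x|\le N^6(1+|v|)$. The other ones are moved by a map $\theta_{t,y}$ with $|t|,|y|\le N^2$.
\end{lemma}

\begin{proof}
In this proof $C$ and $c$ may depend on $\epsilon$, but $K$ may not. The procedure fails if $\omega$, or the state at the start of one of the rounds below, is not good.

\medskip\noindent\textbf{Step 1.} Apply $\Phi_t$, with $t$ uniform among the times in $[0,N+1]$ at which $H_{R_1/2}\le a_0^2$. We fail if these times have measure less than $1/N$. By Proposition \ref{hot}(ii) and \eqref{persist}, applied at the times $j/N$, this has probability at most $N^Ke^{-N}$.

Call a particle of $B(0,N)$ \emph{$\tau$-crowded} if it is within distance $\tau$ of the unit sphere or of another particle. Let $\tau_j=\exp(-8^{-j}\epsilon N)$ and $j_0=\lceil16/\epsilon\rceil$. Outside an event of $\PP$-probability $e^{-N}$, there is $1\le j\le j_0$ such that fewer than $8^j$ particles are $\tau_j$-crowded.

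Otherwise, indeed, we can build a list as follows. For $j=1,\dots,j_0$, repeat $8^{j-1}$ times: pick an unlisted $\tau_j$-crowded particle, list its neighbour if needed, and then list the particle. Each picked particle lies in a set of volume $C\tau_j$ determined by the earlier entries. The expected number of such lists is at most $N^C\prod_j\tau_j^{8^{j-1}}\le N^Ce^{-2N}$.

We fail if there is no such $j$. Otherwise put $\tau=\tau_j$ and $k=8^j$, so that
\begin{equation}\label{ktau}
k\le C,\qquad\tau\le e^{-cN},\qquad\tau^{-k}=e^{\epsilon N}.
\end{equation}
The remaining steps consist of at most $3k$ rounds, of total duration less than $1/N$. Each round has a level $a$, which bounds $\sqrt{H_{3L}}$ and the speeds within distance $3L$. It uses velocities of order $A=Ca$, with $C$ large, and the next level is $CA$. All levels are thus at most $Ca_0$, and $e^{CA^2}=e^{o(N)}$.

\medskip\noindent\textbf{Step 2.} We make all gaps at least $2\tau^4$. Suppose that $m\in[1,k]$ particles have gap at most $h$, starting with $h=\tau$. Let $n_1,\dots,n_m$ be their directions and $S=M\,\mathrm{Id}+\sum n_i\otimes n_i$. Since $d\ge3$, we can draw $n_0$ with bounded density among the unit vectors at distance at least $c$ from all the spaces $\operatorname{span}(Sn_i,n_j)$.

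Let $t_1=ch/A$. Add a particle in the direction $n_0$, with gap in $(0,At_1/8)$, inward normal speed in $[A,2A]$ and tangential speed in $[C_2A,2C_2A]$. Draw it uniformly among those which are free in the past (Lemma \ref{free}).

Up to time $t_1$, nearby bodies move by at most $h/100$, so only these $m+1$ particles collide. They do so at most $C$ times by Lemma \ref{det}(i), with normals constant up to $O(h)$. The new particle keeps its tangential velocity up to $O(hA)$. By conservation of energy, for $C_2$ large, its speed relative to the ball stays above $1$.

Its total impulse $P$ is at least $cA$ from time $t_1/2$ on. Otherwise the ball would keep a speed below $A/4$, and the particle would enter it. The other particles have velocities $v_i=s_in_i+O(a)$ for some scalars $s_i$, and conservation of momentum reads
$$SV+\sum_{j=1}^m(s_j-V\cdot n_j)n_j=-Pn_0+O(a).$$
Suppose that $|V-v_i|\le1$ for some $i$, at a time in $[t_1/2,t_1]$. Then $V=s_in_i+O(a)$. By the choice of $n_0$, at least two indices $j$ then have $|s_j-V\cdot n_j|\ge cA$.

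Between two collisions, a particle of relative speed at least $1$ has gap below $h^3$ for a time at most $Ch^{3/2}$. A particle of relative normal speed at least $cA$ has gap below $c'h$ for a time at most $Cc'h/A$. So, for $c'$ small, half of the times $t\in[t_1/2,t_1]$ have the following property: either all gaps exceed $h^3$, or at most $m-1$ gaps are below $c'h$.

Apply $\Phi_t$ with $t$ uniform among them. In the second case, repeat with $c'h$ in place of $h$. There are at most $k$ rounds. Each is a step of Lemma \ref{basic} and has weight $\tau^{-K}$.

\medskip\noindent\textbf{Step 3.} We now split the tight groups of particles which block the ball. Consider the particles located in $B(0,2L)$ at the end of Step 2. For $s>0$, join those at distance less than $s$, and call the connected components classes. Let $\nu(s)$ be the number of particles minus the number of classes. We start from $s=\tau^5$. A class then contains at most one particle which is neither crowded nor added, so $\nu(s)\le2k$.

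Let $q=\tau^{4d}$. Each round replaces $s$ by $q^3s$ and decreases $\nu$. If $\nu(q^3s)<\nu(s)$, there is nothing to do. Otherwise the classes have diameter at most $2kq^3s$, and are at distance at least $s$ from each other. Put $\delta=q^2s$, and draw $y$ uniformly in $B(0,L)$.

In bipolar coordinates, one sees that
\begin{equation}\label{shell}
\Big|\Big\{y':\big||x-y'|-1\big|\le h,\ \big||x'-y'|-1\big|\le h\Big\}\Big|\le\frac{Ch^2}{|x-x'|}.
\end{equation}
A ray which meets this set spends a length $h$ in the same set with $2h$. All gaps are at least $\tau^4$. Hence, with probability $1-O(N^2q\tau^{-4(d-1)})=1-o(1)$, no point of $[0,y]$ is within $qs$ of two unit spheres centred in different classes. We condition on this event.

Say that $y$ is blocked if $[0,y]$ comes within $1+30\delta$ of a class with several particles. If this has probability at most $1/10$, we stop. Then (iii) holds, because $\delta\ge\tau^{Kk}=\delta_*$. This happens at the latest when $\nu=0$.

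\medskip\noindent\textbf{Step 4.} Otherwise, condition on $y$ being blocked. Draw $y'$ uniformly on the piece of length $\delta$ of the segment which precedes the first blocking point. Move the ball to $y'$ and empty $U_{y'}$, as in \eqref{dig}. Let $n$ be the direction of the blocking class. Draw the velocity uniformly within distance $1$ of $A(n+n')$, for a unit vector $n'\perp n$. Run the flow for a time $t\in[100\delta/A,200\delta/A]$.

Only this class is hit, at most $C$ times, with normals $n+O(\delta)$. Let $\mu=2M/(M+1)\in(0,2)$. The first collision occurs before $64\delta/A$. Up to $O(a)$, it gives the normal velocities $\mu A$ to the particle and $(\mu-1)A$ to the ball. Afterwards the normal velocity of the ball decreases and those of the particles increase. By \eqref{coll}, the other particles therefore keep a normal velocity at most $\mu(\mu-1)_+A+O(a)$. At time $t$ the first particle is thus at distance at least $c\delta$ from the rest of its class, and $\nu(q^3s)$ is smaller than the former $\nu(s)$.

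The tangential velocities relative to the ball exceed $A/2$. As in Step 2, all gaps exceed $\delta^3$ for half of the values of $t$, and we draw $t$ uniformly among them.

Then move the ball straight to $y'$, go back to $0$ along the segment, and redraw $V$ uniformly in $B(0,1)$. Proposition \ref{merge} applies with $\delta^3$. Indeed, nearby particles outside the class have moved by less than $\delta/4$. Those of the class have moved along $+n$, up to $\delta/4$, hence away from the points of the segment which are within $1+C\delta$ of them.

\medskip\noindent\textbf{Step 5.} We check that such a round has weight $\tau^{-K}$, however small $\delta$ is. The point $y'$ has conditional density at most $C\tau^{-4d}/\delta$. Starting from $\PP$, the joint law of the position of the ball and of the state before the flow is thus at most $\tau^{-K}\delta^{-1}\,dy'\otimes\PP$. The map $(y',\omega)\mapsto(y'+X_t,\Phi_t\omega)$ preserves $dy'\otimes\PP$, and the choice of $t$ costs a factor $2$.

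Given the final configuration, the position of the ball after the flow lies within $C\delta$ of one of at most $CN$ unit spheres. Integrating over this position gives a factor $CN\delta$, which cancels $\delta^{-1}$.

By \eqref{ktau}, the product of the weights of all rounds is at most $e^{K\epsilon N}$, which gives (i). Within a round, all costs, densities and intermediate weights are at most $e^{K\epsilon N}$ too. Summing the variations of $f$ over the rounds gives (ii). Point (iv) holds by construction: goodness and freeness are almost surely decided by the particles with $|x|\le N^5(1+|v|)$ in the current state.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poinc}]
We write $\Gamma$ for any quantity $e^{K\epsilon N}$. It suffices to prove the bound $\Gamma\CE(f)$.

\medskip\noindent\textbf{Step 1.} Let $\tilde f(\xi)$ be the lowest median of $\bar f(\theta_y\xi)$ for $y$ uniform in $B(0,L)$. We claim that, for each basis vector $e_i$,
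\begin{equation}\label{grad}
\EE|\tilde f(\theta_{e_i}\xi)-\tilde f(\xi)|\le\Gamma\CE(f).
\end{equation}
Outside an event of probability $Ce^{-N}$, we have $\sum_{|x|\le3L}(1+|v|^2)\le CN$, and at most $C_\epsilon$ particles are $e^{-\epsilon N}$-crowded. The points $y$ with $H_{2R}(0,\theta_y\xi)>a_*^2$ are then covered by $CN^{2\alpha}$ balls of radius $4R$.

Draw $y$ and $y'$ uniformly in $B(0,L)$ and $B(e_i,L)$. The segment $[y,y']$ meets one of these balls, or comes within $2$ of a crowded particle, with probability $O(N^{2\alpha}(R/L)^{d-1})=o(1)$. By \eqref{shell} for the other pairs of particles, it is open with probability $1-o(1)$. Moreover, with probability at least $1/4$, $|\bar f(\theta_y\xi)-\bar f(\theta_{y'}\xi)|$ is at least the difference of the medians. So \eqref{grad} follows from \eqref{jump}.

In the same way, Lemma \ref{exit}, Proposition \ref{merge} and \eqref{jump} give
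$$\EE\big[|f(\omega)-\tilde f(\eta^*)|\,;\text{ success}\big]\le\Gamma\CE(f).$$

\medskip\noindent\textbf{Step 2.} The signed measure $\EE[V^1;\text{ success},\ \eta^*\in\cdot\,]$ has a density $g$ with respect to the law of $\xi$, and $|g|\le\Gamma$. By Step 1, $\EE[V^1f]$ differs from $\EE[g\tilde f]$ by at most $\Gamma\CE(f)$. Since $\EE V^1=0$, we have $|\EE g|\le\Gamma e^{-N/2}$.

By Lemma \ref{exit}(iv), $g$ depends only on the particles with $|x|\le N^7(1+|v|)$. Discard the particles of speed above $N$ from its argument, and subtract the mean. This changes $g$ by at most $\Gamma e^{-N/2}$ in $L^1$. We may thus assume that $g$ is centred and depends only on the particles in $B(0,2N^8)$.

\medskip\noindent\textbf{Step 3.} Let $G_\beta$ be the kernel of $(\beta-\Delta)^{-1}$ on $\mathbb Z^d$, and $u=\sum_yG_\beta(y)\,g\circ\theta_y$. With $\nabla_iu=u\circ\theta_{e_i}-u$, we have
$$\EE[g\tilde f]=\beta\,\EE[u\tilde f]+\sum_i\EE[\nabla_iu\,\nabla_i\tilde f].$$
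Since $d\ge3$, $\beta\sum G_\beta^2+\sum|\nabla G_\beta|^2=G_\beta(0)\le C$. The variables $g\circ\theta_y$ split into $N^K$ families of independent variables. Hence $\beta u\to0$ in $L^2$ as $\beta\to0$. By Hoeffding's inequality, $\nabla_iu$ is sub-Gaussian with constant $\Gamma$, uniformly in $\beta$. Truncating it at $N\Gamma$ and using \eqref{grad}, we get $|\EE[g\tilde f]|\le\Gamma\CE(f)$.
\end{proof}

\subsection{Proof of Proposition \ref{moment}}

Let $P_\pm$ be the conditional expectation which integrates out the particles of $\CK^\pm$. These two operators commute.

\begin{lemma}\label{proj}
Let $0\le F\le1$ and $D=e^{-N/2}+\sup_{|s|\le4N^2}\EE|F\circ\Phi_s-F|$. The test function $f=P_+P_-F$ satisfies $\CE(f)\le CD+C\sqrt{ND(\EE F+e^{-N})}$.
\end{lemma}

\begin{proof}
It suffices to bound $\EE|f\circ\Phi_s-f|$ for $s\in[N^2,4N^2]$. Let $P^s_\pm$ be the same operators acting on the state at time $s$. Let $G$ be the event that \eqref{flight} holds on $[0,s]$, so that $\PP(G^c)\le CN^2e^{-N}$.

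On $G$, the operator $P_-^s$ resamples the particles $z$ with $\theta_{s,X_s}z\in\CK^-$, and these belong to $\CK^-$. Neither this operation nor the resampling of $\CK^+$ affects the ball on $[0,s]$. Thus $P_-^sP_-=P_-$ and $P_-^sP_+=P_+P_-^s$ on $G$.

Replace $F$ by $F+e^{-N}$, and put $g=P_-^sF$ and $g_0=P_-F$. The first identity, applied to $\log g_0$, gives $\EE[g\log g_0]=\EE[g_0\log g_0]+O(ND)$. Next, $g$ has the law of $P_-(F\circ\Phi_{-s})$, and $x\log x$ is $CN$-Lipschitz on $[e^{-N},2]$. So $\EE[g\log g]=\EE[g_0\log g_0]+O(ND)$. By Pinsker's inequality,
$$\EE|P_-^sF-P_-F|\le C\sqrt{ND\,\EE F}.$$
The same holds for $P_+$ by time reversal. Up to errors of the required size in $L^1$, we conclude that
$$f\circ\Phi_s\approx P_-^sP_+^sF\approx P_-^sP_+F\approx P_+P_-^sF\approx f .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
Let $E=\{X^1_T>T^{1/2+\epsilon}\}$, $\beta=\PP(E)$ and $N=\lceil A\log T\rceil$. Suppose that $\beta\ge Te^{-N/2}$. The function $F=T^{-1}\int_0^T\one_E\circ\Phi_{-t}\,dt$ has mean $\beta$, and $D\le CN^2\beta/T$. Lemma \ref{proj} and Proposition \ref{poinc}, used with $\epsilon/(2A)$, give
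$$\beta\,T^{\epsilon-1/2}\le T^{-1}\EE[X_T^1\one_E]=\EE[V^1f]\le CT^{\epsilon/2}N^2\beta\,T^{-1/2}.$$
This is false for large $T$. Hence $\beta\le T^{1-A/2}$. Since $A$ and $\epsilon$ are arbitrary, the tail bound follows by isotropy. The moment bound follows from it and from $\|X_T\|_{2p}\le C_pT$.
\end{proof}

\section{Construction of the coupling}\label{S6}

In this section we show that the past and the future of the ball are almost independent on the diffusive scale.

\begin{prop}\label{indep}
There is $\kappa>0$ with the following property. Let $F$ and $F'$ be of the form $\phi(T^{-1/2}X_{t_1},\dots,T^{-1/2}X_{t_m})$, with $t_i\in[0,T]$ and $\phi$ $1$-Lipschitz and bounded by $1$. Then $|\operatorname{Cov}(F,F'\circ J)|\le C_mT^{-\kappa}$.
\end{prop}

We first estimate the effect of the slow particles.

\begin{lemma}\label{slow}
Let $\ell\ge1$ and $O_\ell=\{(x,v):x\cdot v\ge\ell|v|^2-|v|\}$. With probability at least $1-C\ell^{-1/4}$, no particle starting in $O_\ell$ collides at a positive time.
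\end{lemma}

\begin{proof}
At a first collision $x+tv=X_t+n$. Multiplying by $v$ gives $|v|\le(|X_t|+2)/(\ell+t)$. By Lemma \ref{first}, $d\ge3$ and Proposition \ref{moment}, the expected number of such collisions is at most
$$C\int_0^\infty\frac{\EE[(1+|V_t|)(2+|X_t|)^3]}{(\ell+t)^3}\,dt\le C\int_0^\infty\frac{(1+t)^{7/4}}{(\ell+t)^3}\,dt\le C\ell^{-1/4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{indep}]
We may assume that $T$ is large and that $F,F'$ take values in $[0,1]$.

\medskip\noindent\textbf{Step 1.} Let $N=\lceil4\log T\rceil$. Let $F_0$ be $F$ times the indicator that \eqref{flight} holds on $[0,T]$. Then $\EE|F-F_0|\le CT^{-3}$, and $F_0$ does not depend on the particles of $\CK^+$. Set $f=P_+P_-F_0$, and define $F_0'$ and $f'$ likewise. Given $V$ and the particles outside $\CK^+\cup\CK^-$, the variables $F_0$ and $F_0'\circ J$ are independent. It therefore suffices to bound $\operatorname{Cov}(f,f'\circ J)$.

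Since $\EE|X_t\circ\Phi_s-X_t|\le C|s|$, Lemma \ref{proj} gives $\CE(f)\le T^{-1/5}$. Apply Proposition \ref{merge} to the constant path, with $a^2=\gamma\log T$ and $\delta=T^{-\gamma}$. Let $W$ be an independent copy of $V$. The conditions of that proposition fail for $(V,\eta)$ and $(W,\eta)$ with probability at most $CT^{-c\gamma}$, and the cost is $T^{C\gamma}$. Choosing $\gamma$ small, we find $\kappa_1>0$ such that
\begin{equation}\label{step}
\EE|f(\Phi_h(W,\eta))-f(V,\eta)|\le CT^{-\kappa_1},\qquad h\in[0,1].
\end{equation}

\medskip\noindent\textbf{Step 2.} Let $\omega_0$ and $\tilde\omega_0$ have law $\PP$, share the set $\eta_{\rm in}$ of particles with $x\cdot v<0$, and be otherwise independent. Let $\ell=\lfloor T^{\kappa_1/6}\rfloor$, $h=\ell^{-4}$ and $k=\ell^5$. With the same independent copies $W_j$ of $V$ for both processes, set
$$\omega_{j+1}=\Phi_h(W_j,\eta_j),\qquad\tilde\omega_{j+1}=\Phi_h(W_j,\tilde\eta_j),\qquad0\le j<k .$$
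All these states have law $\PP$. By \eqref{step}, $f$ varies along each chain by at most $CT^{-\kappa_1/6}$ in $L^1$.

The ball hardly moves. A step contains a collision with probability at most $Ch$, so $\EE|V_s-V_0|\le C\sqrt h$ for $s\le h$. By Doob's inequality, the maximal displacement up to time $kh=\ell$ has mean at most $C(h\sqrt k+kh^{3/2})\le C/\ell$.

Hence, with probability at least $1-C\ell^{-1/2}$, the first ball stays within $\ell^{-1/2}$ of the origin, and all initial gaps of both copies exceed $\ell^{-1/2}$. The particles with $x\cdot v\ge0$ move away from the origin, so they then never touch this ball. On this event the two balls coincide, and $\omega_k$ and $\tilde\omega_k$ differ only in $O_\ell$.

\medskip\noindent\textbf{Step 3.} By Lemma \ref{slow}, resampling the particles of $O_\ell$ changes $F_0$ with probability at most $C\ell^{-1/4}$. So $f$ is within $C\ell^{-1/4}$, in $L^1$, of a function which ignores them. With Step 2,$$\EE\big|f-\EE[f\mid\eta_{\rm in}]\big|\le\EE|f(\omega_0)-f(\tilde\omega_0)|\le CT^{-\kappa_1/24}.$$
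Likewise, $f'\circ J$ is close to a function of the particles with $x\cdot v>0$. These are independent of $\eta_{\rm in}$, which ends the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S7}

\noindent\textbf{Step 1.} We study $m_p(t)=\EE(X^1_t)^p$, which vanishes for odd $p$. For $s,t\le T$, $X_{s+t}$ has the law of $X_t-X_s\circ J$. Truncate both terms at $T^{1/2+\kappa/8}$, which is harmless by Proposition \ref{moment}. Proposition \ref{indep} then gives, for $T\ge1$,
\begin{align*}
|m_2(s+t)-m_2(s)-m_2(t)|&\le CT^{1-\kappa/2},\\
m_4(2T)&\le2m_4(T)+6m_2(T)^2+CT^{2-\kappa/2}.
\end{align*}
By the first inequality, $\lim_j2^{-j}m_2(2^jt)$ exists. It is additive and non-negative in $t$, so it equals $\sigma^2t$ for some $\sigma\ge0$, and $m_2(T)=\sigma^2T+O(T^{1-\kappa/2})$. The second inequality and the trivial bound $m_4(t)\le Ct^4$ now give $m_4(t)\le Ct^2$ for all $t$.

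\medskip\noindent\textbf{Step 2.} By Kolmogorov's criterion, the rescaled processes are tight. Any limit is continuous and has stationary increments, which are independent by Proposition \ref{indep}. It is thus a Brownian motion. It is centred with covariance $\sigma^2\mathrm{Id}$, by isotropy and uniform integrability.

\medskip\noindent\textbf{Step 3.} It remains to show that $\sigma>0$. Let $\PP^u$ be the law obtained by adding $ue_1$ to all velocities, $u\in[0,1]$, and let $\lambda^u$ be the corresponding intensity. By Galilean invariance, $X_T^1$ has under $\PP^u$ the law of $X_T^1+uT$ under $\PP$.

Let $|\phi|\le1$ and $\Psi=\phi(X^1_T)\one\{\sup_{[0,T]}|X_t|<b\}$. This variable depends only on $V$ and on the particles of a set $A$ of finite intensity, namely those with $|x|\le b+1+T|v|$. Differentiating their density, we get
$$\frac d{du}\EE^u\Psi=\EE^u\Big[\Psi\Big(M(V^1-u)+\int_A(v^1-u)\,(\eta-\lambda^u)(dz)\Big)\Big].$$
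Adding a particle with $\zeta(z)>T$ does not change $\Psi$. By Mecke's formula, we may therefore restrict the integral to $\{\zeta\le T\}$, a set contained in $A$ when $\Psi\ne0$. By Lemma \ref{first}, the integral over this set is a martingale of variance at most $CT$.

Letting $b\to\infty$, we obtain $|\EE\phi(X_T^1+uT)-\EE\phi(X_T^1)|\le Cu\sqrt T$ for $T\ge1$. If $\sigma$ were $0$, the choice $u=\beta/\sqrt T$ and $\phi(x)=\min(1,|x|/(\beta\sqrt T))$ would give $1\le C\beta$ for every $\beta>0$. Hence $\sigma>0$. \qed

\end{document}
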